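# Likelihood ratio confidence intervals for nonparametric empirical Bayes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Gaussian location mixtures with an unspecified mixing distribution, and prove Wilks' theorem for values of the mixture density and for posterior moments, such as the Bayes rule $E(\theta\mid X=x)$. If the true mixing distribution has bounded, infinite support, twice the log likelihood ratio for restrictions at $d$ points converges to $\chi^2_d$. The likelihood is maximized over all mixing distributions on the line, and no smoothness is assumed. The result also holds in the compound decision model, where the means are fixed. The resulting intervals have asymptotically exact coverage without tuning or bias correction, and we determine their length. The proof carries the Lagrange multiplier method of Groeneboom and Jongbloed [3] over to a model that has no cusum diagram.

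## 1. Introduction

The nonparametric maximum likelihood estimator (MLE) of a mixing distribution [9] is a standard tool of empirical Bayes analysis. With $\varphi$ the standard normal density, it maximizes

$$
\ell(G)=\sum_{i=1}^n\log f_G(X_i),\qquad f_G(y)=\int\varphi(y-\theta)\,dG(\theta),
$$

over all probability measures $G$ on $\mathbb R$. Its global risk has been studied in depth [2, 5, 7]. Much less is known about confidence intervals for the quantities computed from it.

The natural approach is to invert a likelihood ratio (LR) test. Profile likelihoods for functionals of $G$ are discussed in Lindsay's monograph [13], but to our knowledge the null distribution of this test for a posterior mean or a density value has remained unknown. The semiparametric Wilks theorem of [14] concerns parameters that can be estimated at rate $\sqrt n$, as does the limit theory for Poisson mixtures in [11]. The results on Gaussian mixtures closest to ours concern the simple hypothesis $G=G_0$. That LR statistic diverges if $G_0$ is a point mass [4]. If the means are confined to a known bounded set, it is tight exactly when $G_0$ has finite support [19].

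A different approach is taken by Ignatiadis and Wager [6], who use either a confidence set for the whole marginal distribution or an affine estimator with a worst-case bias allowance. Their intervals apply to more functionals than ours and have asymptotic coverage at least equal to the nominal level. We show that, for posterior moments, the likelihood itself gives intervals with exactly the nominal asymptotic coverage. Two models are treated together.

**Example 1.1** (Empirical Bayes). Let $X_i\mid\theta_i\sim N(\theta_i,1)$, where the unobserved $\theta_i$ are a sample from $G_0$. The main object of interest is the Bayes rule $E_{G_0}(\theta\mid X=x)$. We prove that the LR statistic for its value is asymptotically $\chi^2_1$, for every $x$ and every $G_0$ with bounded, infinite support. Such a $G_0$ may be discrete, singular, or a mixture of a spike and a density. If it has an absolutely continuous component, the interval has length of order $n^{-1/2}(\log n/\log\log n)^{3/4}$.

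**Example 1.2** (The compound decision model). Now let $\theta_1,\dots,\theta_n$ be fixed, uniformly bounded numbers with empirical distribution $G_0$. The Bayes rule for $G_0$ is the best rule that can be applied to each coordinate separately; see [7]. Here $\ell$ is only a working likelihood. Nevertheless, the same limit holds if all weak limit points of $G_0$ have infinite support.

Our method comes from [3], where the universal LR limit of [1] was extended to decreasing densities. There the pointwise restriction and the restriction on total mass are absorbed, through Lagrange multipliers, into the cusum diagram that characterizes the MLE. The LR theory is then derived from the behavior of the multiplier. We modify the gradient function of the mixture likelihood in the same way.

The min-max formula used in [3] has no analogue here. In its place we show that the modified MLE almost solves the score equations for polynomials of degree below a certain $K$, and that the remaining degrees have a negligible effect at any fixed point. The functional therefore responds linearly to the multiplier, which produces a chi-square limit.

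## 2. Confidence intervals for the mixture density

Let $X_1,\dots,X_n$ be independent, with densities $f_{G_1},\dots,f_{G_n}$. The $G_i$ may depend on $n$ and are supported in a fixed interval $[-B,B]$, which the statistician need not know. Put $G_0=n^{-1}\sum_iG_i$ and $f_0=f_{G_0}$. This covers both examples. Define

$$
h_k=\min\Big\{\int p^2\,dG_0:\ p\text{ monic of degree }k\Big\},\qquad
m=\min\{k\ge1: nh_k^2\le(2k)!\},\qquad K=2m. \tag{2.1}
$$

Our only further assumption is

$$
K\to\infty\quad\text{as }n\to\infty. \tag{2.2}
$$

**Remark 2.1.** The zeros of $p$ in (2.1) can be confined to $[-B,B]$, so $h_k$ is weakly continuous in $G_0$. It is positive if $G_0$ has infinite support. Hence (2.2) holds whenever all weak limit points of $G_0$ have infinite support.

Since $h_k\le B^{2k}$, we always have $K=O(\log n/\log\log n)$. If $G_0$ is fixed and has a nonzero absolutely continuous component, then $h_k\ge c^k$ for some $c>0$. This follows from Pólya's inequality, by which $\{|p|\le u^k\}$ has Lebesgue measure at most $4u$. In that case $K\sim\log n/\log\log n$.

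Fix distinct points $x_1,\dots,x_d$ and integers $r_1,\dots,r_d\ge0$. Let $q_j$ be a monic polynomial of degree $r_j$, whose coefficients may depend on $n$ but are bounded. We restrict the values of the functionals $\int q_j(\theta)\varphi(x_j-\theta)\,dG(\theta)$, which include $f_G(x_j)$ and its derivatives. They are standardized by

$$
\sigma_j^2=\frac{f_0(x_j)K^{r_j+1/2}}{(2r_j+1)\pi},\qquad
\tau_j(\theta)=\frac{q_j(\theta)\varphi(x_j-\theta)}{\sigma_j},\qquad
S(G)=\sqrt n\int\tau\,d(G-G_0)\in\mathbb R^d.
$$

The standardization does not affect the LR statistic. Let $\hat G_t$ denote any maximizer of $\ell(G)+t\cdot S(G)$, where $t\in\mathbb R^d$ is a Lagrange multiplier.

**Lemma 2.1.** *Let $t$ lie in a bounded set and let $n$ be large. Then $\hat G_t$ exists and maximizes $\ell$ under the restriction $S(G)=S(\hat G_t)$. The modified gradient function*

$$
D(\theta)=\frac1{\sqrt n}\sum_{i=1}^n\frac{\varphi(X_i-\theta)}{f_{\hat G_t}(X_i)}+t\cdot\tau(\theta)-\lambda,
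\qquad \lambda=\sqrt n+t\cdot\int\tau\,d\hat G_t, \tag{2.3}
$$

*satisfies $D\le0$, with equality on the support of $\hat G_t$. Each support point is within $\sqrt{2\log 4n}$ of an observation.*

*Proof.* The functions $\varphi(X_i-\cdot)$ and $\tau$ are continuous and vanish at infinity. So the criterion has a maximum on the vaguely compact set of subprobability measures. Normalizing a measure of mass $c<1$ raises $\ell$ by $n\log(1/c)$ and changes $t\cdot S$ by $O(\sqrt n(1-c))$. Thus maximizers have mass one, and they clearly solve the restricted problem.

The derivative of the criterion in the direction $\delta_\theta-\hat G_t$ is $\sqrt nD(\theta)$, so $D\le0$. Equality on the support follows from $\int D\,d\hat G_t=0$. Finally, $D(X_i)\le0$ gives $f_{\hat G_t}(X_i)\ge\varphi(0)/(2n)$. If $D(\theta)=0$, one of the ratios in (2.3) is at least $1/2$, so $\varphi(X_i-\theta)\ge\varphi(0)/(4n)$ for that $i$. ∎

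**Remark 2.2.** For $t=0$ this is the usual gradient condition [13]. For uniform kernels, the inequalities $D\le0$ and the relation between the multipliers $\lambda$ and $t$ are those behind the modified cusum diagram in Section 3 of [3].

The main work lies in the next lemma. It is proved in Section 6, using the estimates of Section 5.

**Lemma 2.2.** *Under (2.2) there are random vectors $\xi_n\to_{\mathcal D}N(0,I_d)$, not depending on $t$ or on the lower order coefficients of the $q_j$, such that for each fixed $t$,*

$$
S(\hat G_t)=\xi_n+t+o_p(1).
$$

**Theorem 2.1.** *Assume (2.2) and fix $s\in\mathbb R^d$. With probability tending to one, the maximum of $\ell$ under $S(G)=s$ is attained by some $\hat G_{\hat t}$, where $\hat t=s-\xi_n+o_p(1)$. Moreover,*

$$
2\Big\{\max_G\ell(G)-\sup_{S(G)=s}\ell(G)\Big\}=|s-\xi_n|^2+o_p(1). \tag{2.4}
$$

*In particular, under the null hypothesis $s=0$, the statistic converges in distribution to $\chi^2_d$.*

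*Proof.* The function $V(t)=\max_G\{\ell(G)+t\cdot S(G)\}$ is convex. It is a maximum of affine functions over the compact set of subprobability measures, and the maximizers form a convex set. Its subgradients at $t$ are therefore exactly the vectors $S(\hat G_t)$.

Divide the segment from $0$ to $t$ into $J$ equal parts. Bound the increments of $V$ above and below by the subgradients at the endpoints, apply Lemma 2.2, and then let $J\to\infty$. This gives

$$
V(t)-V(0)-t\cdot\xi_n\to_p\tfrac12|t|^2.
$$

Pointwise convergence in probability of convex functions is uniform on compact sets [15]. Since $\xi_n$ is tight, $V(t)-t\cdot s$ has, with probability tending to one, a minimizer $\hat t=s-\xi_n+o_p(1)$. The minimum is $V(0)-\frac12|s-\xi_n|^2+o_p(1)$. As $s$ is a subgradient at $\hat t$, some $\hat G_{\hat t}$ satisfies $S(\hat G_{\hat t})=s$. By Lemma 2.1, the restricted maximum of $\ell$ equals $V(\hat t)-\hat t\cdot s$. ∎

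Taking $d=1$ and $q_1=1$ and inverting the test gives a confidence set for $f_0(x_1)$ with asymptotically exact coverage.

## 3. Confidence intervals for posterior moments

Posterior moments are not linear in $G$, but prescribing their values is a linear restriction. For $r_1,\dots,r_d\ge1$ and $a\in\mathbb R^d$, put

$$
\psi_j(G)=\frac{\int\theta^{r_j}\varphi(x_j-\theta)\,dG(\theta)}{f_G(x_j)},\qquad
\mathrm{LR}_n(a)=2\Big\{\max_G\ell(G)-\sup_{\psi(G)=a}\ell(G)\Big\}.
$$

**Theorem 3.1.** *Under (2.2), and in particular in Examples 1.1 and 1.2,*

$$
\mathrm{LR}_n(\psi(G_0))\to_{\mathcal D}\chi_d^2 .
$$

*Let $d=1$, drop the index $j$, and let $z$ be the $(1-\alpha/2)$-quantile of $N(0,1)$. Then $\{a:\mathrm{LR}_n(a)\le z^2\}$ is an interval whose coverage tends to $1-\alpha$. Its endpoints are*

$$
\psi(G_0)+\Big\{\frac{K^{r+1/2}}{(2r+1)\pi nf_0(x)}\Big\}^{1/2}\{\xi_n\pm z+o_p(1)\}. \tag{3.1}
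$$

*Proof.* Fix $s$ and take

$$
a_j=\psi_j(G_0)+\frac{s_j\sigma_j}{\sqrt nf_0(x_j)},\qquad q_j(\theta)=\theta^{r_j}-a_j.
$$

Then $\psi(G)=a$ is equivalent to $S(G)=s$. So $\mathrm{LR}_n(a)=|s-\xi_n|^2+o_p(1)$ by Theorem 2.1, with the same $\xi_n$ for all $s$. The choice $s=0$ gives the limit law.

Let $d=1$. The set $\{G:\ell(G)>\max\ell-c\}$ is convex and $\psi$ is continuous along segments, so its image under $\psi$ is an interval. The confidence set is the intersection of these intervals over $c>z^2/2$. Applying the expansion on arbitrarily fine and wide finite grids of values $s$ gives (3.1). ∎

**Remark 3.1.** The theorems allow $G_0$ to vary with $n$. Coverage therefore converges uniformly over every weakly compact class of distributions on $[-B,B]$ with infinite support. An example is the class of all such distributions that dominate a fixed positive multiple of Lebesgue measure on a fixed interval.

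**Remark 3.2.** Condition (2.2) cannot be dropped. Let $G_0=\delta_0$. Each of the true hypotheses $f_G(0)=\varphi(0)$ and $E_G(\theta^2\mid X=x)=0$ forces $G=\delta_0$. The corresponding LR statistic tends to infinity in probability by [4].

## 4. Computation and concluding remarks

For a fixed multiplier, $\hat G_t$ solves the usual concave mixture problem with one extra linear term. For $d=1$ the map $t\mapsto S(\hat G_t)$ is monotone, so the multiplier can be found by bisection. Rescaling the multiplier removes $\sigma$ from the computation, and neither $K$ nor $B$ has to be estimated.

The results are asymptotic, and our bound on the main remainder decreases only like $1/\log K$. We make no claim about accuracy at moderate sample sizes. The proof does not cover mixing distributions with unbounded support, or discontinuous posterior functionals such as the local false sign rate.

## 5. Appendix A

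This section is deterministic. Let $p_0,\dots,p_m$ be the monic orthogonal polynomials of $G_0$, so that $h_k=\int p_k^2\,dG_0$, and write $p=p_m$. Translate the model so that the zeros of $p$ sum to zero. The shift is nonrandom and bounded. The $x_j$ stay bounded and separated, and the $q_j$ stay monic with bounded coefficients. After enlarging $B$, we may assume $B\ge1$ and that all $G_i$ are still supported in $[-B,B]$. Expansion of the logarithm gives

$$
\big|\log|p(z)^2/z^K|\big|\le CK/|z|^2,\qquad z\in\mathbb C,\ |z|\ge2B. \tag{5.1}
$$

Throughout, $n$ is large and $C$ is a constant that may change from line to line. Likewise, $\varepsilon$ denotes a deterministic sequence that tends to zero faster than every power of $1/K$. Put

$$
L=\log n,\quad R=K^{1/4},\quad \Delta=K^{1/8},\quad A=\sqrt K+\Delta,\quad \Omega=(KL)^{1/4}.
$$

Since $K=o(L)$, we have $\sqrt K=o(\Omega)$, $\Omega=o(\sqrt L)$ and $e^{CK}n^{-1/9}\le\varepsilon$.

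Let $M$ be the smallest even integer above $C_1\sqrt K/\log K$, and let $N=K+M$. The constants in factors $e^{C\sqrt K}$ below depend only on $B$. We choose $C_1$ so large that all these factors satisfy

$$
e^{C\sqrt K}K^{-M/9}\le\varepsilon. \tag{5.2}
$$

We work in $L^2(w)$, where $w=\varphi^2/f_0$, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. Both $w/\varphi$ and $f_0/\varphi$ lie between $C^{-1}e^{-B|y|}$ and $Ce^{B|y|}$. Also $-w'/w=y+\beta(y)$, where $\beta(y)=E_{G_0}(\theta\mid X=y)\in[-B,B]$. Hence

$$
\langle g',h\rangle+\langle g,h'\rangle=\langle(y+\beta)g,h\rangle \tag{5.3}
$$

for smooth functions that, with their derivatives, grow at most exponentially.

Let $P_k$ be the orthonormal polynomials of $w$, with positive leading coefficients and recurrence $yP_k=a_{k+1}P_{k+1}+b_kP_k+a_kP_{k-1}$. Let $\Pi_k$ be the projection on polynomials of degree less than $k$, and put $\rho_k(g)=\|(I-\Pi_k)g\|$.

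Estimates of the following type are classical for exponential weights [12]. We include a proof because we need uniformity in $G_0$.

**Lemma 5.1.** *We have $|a_k-\sqrt k|\le B$ and $|b_k|\le B$. Let $P$ have degree at most $k$, let $j\ge0$ be fixed, and let $y_0$ range over a bounded set.*

*(i) For $k\ge C$ and $g$ as in (5.3),*

$$
\|P'\|\le(\sqrt k+C\log k)\|P\|,\qquad(\sqrt k-C\log k)\rho_{k+1}(g)\le\rho_k(g').
$$

*(ii) For real $s$, $\int P^2e^{sy}w\le\exp\{|s|(2\sqrt k+3B)+s^2/2\}\|P\|^2$.*

*(iii) For $k\ge1$, $|P^{(j)}(y_0)|\le Ck^{j/2+1/4}\|P\|$ and $|P_k^{(j)}(y_0)|\le Ck^{j/2-1/4}$.*

*(iv) Let $\kappa=\sum_{i<k}P_i^{(j)}(y_0)P_i$. As $k\to\infty$, uniformly in $G_0$ and $y_0$,*

$$
\|\kappa\|^2\sim\frac{k^{j+1/2}}{(2j+1)\pi w(y_0)},
$$

*and the probability density $\kappa^2w/\|\kappa\|^2$ concentrates at $y_0$.*

*Proof.* Apply (5.3) to $(P_k,P_{k-1})$ and to $(P_k,P_k)$. This gives $|k/a_k-a_k|\le B$ and $|b_k|\le B$, and the first assertion follows.

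(i) Applying (5.3) to $(I-\Pi_{l+1})g$ and $P_l$ gives

$$
\langle g',P_l\rangle=a_{l+1}\langle g,P_{l+1}\rangle+\sum_{i>l}\langle g,P_i\rangle\langle P_i,\beta P_l\rangle. \tag{5.4}
$$

The full matrix $\langle P_i,\beta P_l\rangle$ has norm at most $B$. Its part $i>l$, restricted to $k$ consecutive values of $l$, has norm at most $C\log(2k)$, as in [10]. Indeed, dyadic splitting writes it as a sum of $O(\log2k)$ matrices, each consisting of rectangular blocks with disjoint rows and columns.

Taking the $\ell^2$ norm of (5.4) over $l<k$ proves the first inequality. For the second, divide by $a_{l+1}$ and take the norm over $l\ge k$, treating the sum separately on the ranges $[2^sk,2^{s+1}k)$. The result is

$$
\rho_{k+1}(g)\le\frac{\rho_k(g')}{\sqrt k-B}+\frac{C\log k}{\sqrt k}\rho_{k+1}(g).
$$

(ii) The recurrence gives $|\langle yP,P\rangle|\le(2\sqrt k+3B)\|P\|^2$. This used only $|\beta|\le B$, so it also applies to the weight $e^{sy}w$, with $y-s$ in place of $y$. Thus the derivative of $\log\int P^2e^{sy}w$ is within $2\sqrt k+3B$ of $s$. Integrate in $s$.

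(iii) The first bound follows from (i) and the local Sobolev inequality $|F(y_0)|^2\le C\|F\|(\|F\|+\|F'\|)$. For the second, let $\kappa$ represent $P\mapsto P^{(j)}(y_0)$ on polynomials of degree at most $k$. Then $\langle(y-y_0)\kappa',\kappa\rangle=j\|\kappa\|^2$, and (5.3) yields

$$
\langle(y+\beta)(y-y_0)\kappa,\kappa\rangle=(2j+1)\|\kappa\|^2.
$$

Hence $\|(y-y_0)\kappa\|\le C\|\kappa\|\le Ck^{j/2+1/4}$. Now use $\langle(y-y_0)\kappa,P_{k+1}\rangle=a_{k+1}P_k^{(j)}(y_0)$.

(iv) We argue along arbitrary sequences of $G_0$ and $y_0$. For $P$ of degree less than $k$ and norm one, consider the rescaled function

$$
z\mapsto w(y_0)^{1/2}k^{-1/4}P(y_0+z/\sqrt k).
$$

By (i), subsequences converge locally with all derivatives, and every limit $\Phi$ satisfies $\|\Phi^{(i)}\|_{L^2(\mathbb R)}\le1$ for all $i$. So the Fourier transform of $\Phi$ is supported in $[-1,1]$, and Cauchy–Schwarz gives $|\Phi^{(j)}(0)|^2\le1/((2j+1)\pi)$. This is the upper bound.

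This value is approached by real Schwartz functions $\Phi$ of norm one with spectrum in $[-\eta,\eta]$, $\eta<1$. For such a $\Phi$, put $g(y)=w(y_0)^{-1/2}k^{1/4}\Phi(\sqrt k(y-y_0))$. Then $\|g\|\to1$ and $\|g^{(i)}\|\le C(\eta\sqrt k)^i$, with $C$ independent of $i$. Iterating (i) gives $\limsup_k\rho_k(g)\le C\eta^i$ for every $i$, so $\rho_k(g)\to0$. The rescalings of $\Pi_kg$ therefore converge locally to $\Phi$ with all derivatives, which proves the lower bound. It also shows that $\kappa/\|\kappa\|$ is approximated arbitrarily well in norm by such functions $g$, which concentrate at $y_0$. ∎

Let $H_k$ be the Hermite polynomials, and write

$$
E_z(y)=e^{zy-z^2/2}=\sum_k\frac{z^kH_k(y)}{k!},\qquad\bar E_z=E_z/\|E_z\|.
$$

Define $T_jg=\sigma_j^{-1}\varphi(x_j)\,(q_j(d/dy)g)(x_j)$, so that $TE_\theta=\tau(\theta)$. We use two further norms,

$$
|g|_*=\sup_ye^{-\Omega|y|}(|g(y)|+|g'(y)|),\qquad
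\|g\|_+=\sum_k(k+1)^{1+\max_jr_j}|\langle g,P_k\rangle|.
$$

If $\|g\|_+<\infty$, Lemma 5.1(iii) shows that the expansion of $g$ converges locally uniformly, together with the derivatives occurring in $T$. It also gives

$$
|Tg|\le CK^{-1/4}\|g\|_+,\qquad |TP_k|\le CK^{-1/2}\quad(K/2\le k\le2K). \tag{5.5}
$$

Lemma 5.1(ii) applies to $\varphi$ as well as to $w$. On polynomials of degree at most $k$, the norms of $L^2(w)$ and $L^2(\varphi)$ thus agree up to a factor $Ce^{C\sqrt k}$. Up to the same factor, they dominate the norm of $L^2(f_0)$. Together with Cauchy's inequality on $|z|=2\sqrt K$, this gives

$$
|H_k|_*\le e^{CK}k!\,(2\sqrt K)^{-k}\quad(k\ge0),\qquad |P|_*\le e^{CK}\|P\|\quad(\deg P\le2K). \tag{5.6}
$$

**Lemma 5.2.**

*(i) For complex $z$, we have $\|E_z\|=e^{|z|^2/2+O(1+|z|)}$, $|\bar E_z|=\bar E_{\operatorname{Re}z}$ and $\|\bar E_z\|_+\le C(1+|z|)^C$.*

*(ii) For real $\theta,\theta'$, we have $\langle(I-\Pi_N)E_\theta,E_{\theta'}\rangle\ge0$ and $\langle P_N,E_\theta\rangle\ge0$.*

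*(iii) Let $\theta\ge\alpha\ge A$ and $|s|\le\sqrt K$, and let $P$ have degree less than $N$ and norm one. Then*

$$
|\langle P,E_\theta\rangle|+\langle\bar E_s,E_\theta\rangle+|TE_\theta|\le Ce^{-(\alpha-\sqrt K)^2/4}\langle\bar E_\alpha,E_\theta\rangle .
$$

*The same holds for $\theta\le-\alpha$, with $\bar E_{-\alpha}$ on the right.*

*Proof.* Put $\Psi(s)=\log\int e^{sy}w$. By (5.3), $|\Psi'(s)-s|\le B$.

(i) The first two statements follow by direct calculation. The third holds because $E_z'=zE_z$, so Lemma 5.1(i) gives $\rho_{k+1}(E_z)\le\rho_k(E_z)/2$ for $k\ge C(1+|z|^2)$.

(ii) This is a total positivity argument [8]. Write $\langle(I-\Pi_N)F_1,F_2\rangle$ as a ratio of Gram determinants and apply Andréief's identity. It becomes a positive multiple of

$$
\int F_1[y_0,\dots,y_N]\,F_2[y_0,\dots,y_N]\prod_{i<l}(y_i-y_l)^2\prod_iw(y_i)\,dy_i,
$$

where the brackets denote divided differences. These are nonnegative if the $N$th derivatives are. As $N$ is even, this is the case for $E_\theta$, $E_{\theta'}$ and $P_N$.

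(iii) Put $\gamma=\alpha-\sqrt N-2B$ and $b=\theta-\alpha+\gamma$. By Cauchy–Schwarz,

$$
\langle P,e^{\theta y}\rangle^2\le e^{\Psi(2\theta-b)}\int P^2e^{by}w.
$$

Lemma 5.1(ii) and the bound on $\Psi'$ now give

$$
\begin{aligned}
\log\frac{\langle P,E_\theta\rangle^2}{\langle\bar E_\alpha,E_\theta\rangle^2}
&\le b(2\sqrt N+3B)+\tfrac12b^2+\Psi(\alpha+\theta-\gamma)-2\Psi(\alpha+\theta)+\Psi(2\alpha)\\
&\le-2b\gamma+\gamma^2\le-\gamma^2 .
\end{aligned}
$$

Similarly,

$$
\log\frac{\langle\bar E_s,E_\theta\rangle}{\langle\bar E_\alpha,E_\theta\rangle}
=-\int_s^\alpha\{\Psi'(u+\theta)-\Psi'(2u)\}\,du\le-\tfrac12(\alpha-s)^2+2B(\alpha-s).
$$

These bounds suffice because $\sqrt N-\sqrt K\to0$ and $\Delta\to\infty$. Finally, $\langle1,E_\theta\rangle\ge C^{-1}e^{-B|\theta|}$, so $|TE_\theta|\le C\langle1,E_\theta\rangle$, and the first bound applies with $P$ constant. ∎

The next lemma describes the high degree part of a mixture. Controlling high moments by low ones through interpolation is a device used for finitely supported $G_0$ in [18] and [19]. Here the degree grows with $n$, and (5.1) limits the loss to $e^{C\sqrt K}$.

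**Lemma 5.3.** *Let $G$ be a finite positive measure on $[-A,A]$, and put*

$$
g=\sqrt n\int E_\theta\,d(G-G_0),\qquad\Gamma=1+\|g\|,\qquad u=(I-\Pi_{K-M})g.
$$

*Let $\nu$ be the restriction of $\sqrt nG$ to $\{|\theta|>R\}$.*

*(i) We can write $g=P+g^\circ+c$, where $\deg P<N$, $\|P\|\le2\Gamma$ and $c=\int(I-\Pi_N)E_\theta\,d\nu$. Here $g^\circ$ is the average over the circle $|z|=\sqrt K$ of $\gamma(z)\bar E_z$, for a function with $|\gamma|\le\varepsilon\Gamma$.*

*(ii) We have $|g|_*\le e^{CK}\Gamma$ and $\|(I-\Pi_{25K})g\|_+\le\varepsilon\Gamma$.*

*(iii) There is a space $W$ of dimension at most $5M$, not depending on $G$, with $\operatorname{dist}(u,W)\le\varepsilon\Gamma$.*

*(iv) We have $|Tu|\le C\sqrt{M/K}\,\|u\|+\varepsilon\Gamma$.*

*Proof.* (i) The moments $\mu_k=\sqrt n\int\theta^k\,d(G-G_0)=\int H_kg\varphi$ satisfy

$$
|\mu_k|\le\|g\|\Big(\int H_k^2f_0\Big)^{1/2}\le\Gamma e^{C\sqrt K}\sqrt{k!},\qquad k\le K.
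$$

Use Cauchy's inequality and $k!/K!\le(e/K)^{K-k}$. For polynomials $F$ of degree at most $K$ we obtain

$$
\sqrt n\Big|\int F\,d(G-G_0)\Big|\le\Gamma e^{C\sqrt K}\sqrt{K!}\,R^{-K}\max_{|z|=R}|F(z)|. \tag{5.7}
$$

By (5.1) and $\sqrt nh_m\le\sqrt{K!}$, the choice $F=p^2$ gives

$$
\sqrt n\int p^2\,d(G+G_0)\le\Gamma e^{C\sqrt K}\sqrt{K!}. \tag{5.8}
$$

For $k\ge K$, let $F_k$ be the remainder of $\theta^k$ on division by $p^2$. The expression

$$
\frac{p(\theta)^2}{2\pi i}\oint\frac{z^k\,dz}{p(z)^2(z-\theta)}
$$

equals $\theta^k-F_k(\theta)$ if $|\theta|\le R$ and the contour is $|z|=2R$. It equals $-F_k(\theta)$ if $|\theta|\ge R$ and the contour is $|z|=R/2$. Thus (5.1) gives $\max_{|z|=R}|F_k(z)|\le e^{C\sqrt K}R^k$ and, for real $\theta$,

$$
|\theta^k1_{\{|\theta|\le R\}}-F_k(\theta)|\le e^{C\sqrt K}(2R)^{k-K}p(\theta)^2.
$$

By (5.7) and (5.8), the truncated moments $\mu_k^\circ=\sqrt n\int_{|\theta|\le R}\theta^k\,d(G-G_0)$ satisfy

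$$
|\mu_k^\circ|\le\Gamma e^{C\sqrt K}\sqrt{K!}\,(2R)^{k-K},\qquad k\ge K. \tag{5.9}
$$

Take $g^\circ=\sum_{k\ge N}\mu_k^\circ H_k/k!$. This is the stated average, with $\gamma(z)=\|E_z\|\sum_{k\ge N}\mu_k^\circ z^{-k}$. Stirling's formula and (5.2) give

$$
|\gamma(z)|\le\Gamma e^{C\sqrt K}(2K^{-1/4})^M\le\varepsilon\Gamma.
$$

The function $P=g-g^\circ-c$ is a polynomial of degree less than $N$. It equals $\Pi_N(g-g^\circ)$, so $\|P\|\le2\Gamma$.

(ii) By (5.1) and (5.8), $\int|\theta|^k\,d\nu\le\Gamma e^{C\sqrt K}\sqrt{K!}A^{k-K}$ for $k\ge K$. Together with (5.9) and the bound on the low moments, this gives $|\mu_k|\le\Gamma e^{C\sqrt K}A^k$ for all $k$. Since $g=\sum_k\mu_kH_k/k!$, the first claim follows from (5.6). The second follows from

$$
\rho_k(g)\le\Gamma e^{C\sqrt K}\sum_{l\ge k}\frac{A^le^{C\sqrt l}}{\sqrt{l!}}\le\Gamma2^{-k},\qquad k\ge25K.
$$

(iii) Split $c=c_0+c_++c_-$, integrating over $\{|\theta|<\sqrt K-\Delta\}$ and over $J_\pm=\pm[\sqrt K-\Delta,A]$, respectively. Lemma 5.2(ii) gives

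$$
\max(\|c_0\|,\|c_+\|,\|c_-\|)\le\|c\|\le\|u\|+\varepsilon\Gamma. \tag{5.10}
$$

Put $\eta=\Delta/(2\sqrt K)$. For $|\theta|<\sqrt K-\Delta$ and $k\ge N$, Lemma 5.1(i) gives $\rho_{k+1}(E_\theta)\le(1-\eta)\rho_k(E_\theta)$. In particular, $\rho_N(E_\theta)\le\eta^{-1/2}\langle P_N,E_\theta\rangle$. This inner product is nonnegative for all real $\theta$, so

$$
\rho_k(c_0)\le\eta^{-1/2}(1-\eta)^{k-N}\langle P_N,c\rangle,\qquad k\ge N.
$$

Since $\eta M$ has order $K^{1/8}/\log K$, we get $\|(I-\Pi_{N+M})c_0\|_+\le\varepsilon\Gamma$. Also $\|g^\circ\|_+\le\varepsilon\Gamma$ by Lemma 5.2(i). Therefore

$$
\|u-u_0-c_+-c_-\|_+\le\varepsilon\Gamma\quad\text{for some }u_0\in\operatorname{span}\{P_k:K-M\le k<N+M\}. \tag{5.11}
$$

Let $W$ be spanned by these $3M$ polynomials and by $(I-\Pi_N)(y^lE_{\pm\sqrt K})$, $0\le l<M$. On $J_\pm$, Stirling's formula and (5.1) give $\|E_\theta\|\le e^{C\sqrt K}p(\theta)^2/\sqrt{K!}$. So (5.8) yields

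$$
\int_{J_\pm}\|E_\theta\|\,d\nu\le\Gamma e^{C\sqrt K}.
$$

For $\theta=\sqrt K+s\in J_+$, the function $E_\theta$ is a multiple of $E_{\sqrt K}e^{sY}$, where $Y=y-2\sqrt K$. Under the density $\bar E_{\sqrt K}^2w$, the cumulant generating function of $Y$ at $b$ is within $B|b|$ of $b^2/2$. So $Y^{2l}$ has mean at most $(Cl)^l$, and $e^{2sY}$ has mean at least $C^{-1}$. Truncating the series of $e^{sY}$ after $M$ terms thus causes a relative error in norm of at most

$$
C\sum_{l\ge M}(C\Delta/\sqrt l)^l\le K^{-M/9}.
$$

The same argument applies to $J_-$. By (5.2), $\operatorname{dist}(c_\pm,W)\le\varepsilon\Gamma$, which proves (iii).

(iv) By (5.5), (5.10) and (5.11), it suffices to bound $Tc_\pm$. We treat $c_+$; the other case is symmetric. For bounded $\chi$, put $c_\chi=\int_{J_+}\chi(\theta)(I-\Pi_N)E_\theta\,d\nu$. Lemma 5.2(ii) gives $\|c_\chi\|\le\|c\|\sup_{J_+}|\chi|$. Differentiation and (5.3) give

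$$
c_\chi'=c_{\theta\chi}+Q_\chi,\qquad Q_\chi=\Pi_N(c_\chi')=a_N\langle c_\chi,P_N\rangle P_{N-1}+\Pi_N(\beta c_\chi). \tag{5.12}
$$

Let $|\chi|\le1$. By Lemma 5.1(iii), $|Q_\chi^{(l)}|\le CK^{l/2+1/4}\|c\|$ on bounded sets, for each fixed $l$. Integrating (5.12),

$$
c_\chi(x)=e^{-s\sqrt K}c_\chi(x+s)-\int_0^se^{-b\sqrt K}\big(c_{(\theta-\sqrt K)\chi}+Q_\chi\big)(x+b)\,db.
$$

Average over $s\in[1,2]$, use the pointwise bound for $Q_\chi$, and apply Cauchy–Schwarz to the other terms. For bounded $x$ this gives $|c_\chi(x)|\le C\Delta K^{-1/4}\|c\|$, uniformly in $\chi$. Repeated differentiation of (5.12) now gives, by induction,

$$
|c_\chi^{(l)}(x)|\le C\Delta K^{l/2-1/4}\|c\|.
$$

Hence $|Tc_+|\le C\Delta K^{-1/2}\|c\|$. Since $\Delta\le\sqrt M$, (iv) follows. ∎

## 6. Appendix B

Fix $t$, and write $\hat G=\hat G_t$, $\hat f=f_{\hat G}$ and

$$
\hat g=\sqrt n(\hat f-f_0)/\varphi=\sqrt n\int E_\theta\,d(\hat G-G_0).
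$$

Thus $S(\hat G)=T\hat g$. For a test function $g$, put $\tilde g=\varphi g/f_0$ and

$$
Z(g)=\frac1{\sqrt n}\sum_i\{\tilde g(X_i)-\mathbb E\tilde g(X_i)\},\qquad
\Lambda(g)=\frac1{\sqrt n}\sum_i\frac{(\varphi g)(X_i)}{\hat f(X_i)}+t\cdot Tg-\lambda\int\varphi g .
$$

Then $\mathbb E|Z(g)|^2\le\|g\|^2$ for nonrandom $g$. The function in (2.3) is $D(\theta)=\Lambda(E_\theta)$, and it extends to an entire function. We first linearize $\Lambda$.

**Lemma 6.1.** *With probability tending to one, simultaneously for all smooth $g$ with $|g|_*<\infty$,*

$$
\Lambda(g)=Z(g)-\langle g,\hat g\rangle+t\cdot Tg+O\big(K^{-1/4}\|g\|+n^{-1/9}|g|_*\big), \tag{6.1}
$$

$$
|\langle g,\hat g\rangle|\le L^C\|g\|+n^{-1/9}|g|_*,\qquad |Z(g)|\le K\|g\|_+. \tag{6.2}
$$

*Proof.* All statements below hold on events that do not depend on $g$ and have probability tending to one. Chebyshev's inequality gives $|Z(P_k)|\le K(k+1)$ for all $k$, and hence the last bound. By Lemma 2.1, the observations and the support of $\hat G$ lie in $J=[-4\sqrt L,4\sqrt L]$.

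Let $\mathcal H^2=\int(\hat f^{1/2}-f_0^{1/2})^2$. By Theorem 3.1 of [2], the densities $f_G$ with $G$ supported in $J$ have an $n^{-2}$-net in the supremum norm with log cardinality $O(L^2)$. For an element $f$ of the net, put $\bar f=(f+n^{-2})1_J$. Independence gives

$$
\mathbb E\prod_i(\bar f/f_0)^{1/2}(X_i)\le\exp\Big\{n\int(\bar ff_0)^{1/2}-n\Big\}.
$$

Apply Markov's inequality and a union bound, and then choose $\bar f$ with $\hat f\le\bar f\le\hat f+2n^{-2}$ on $J$. We obtain

$$
\ell(\hat G)-\ell(G_0)\le-n\mathcal H^2+CL^2. \tag{6.3}
$$

The Fourier transform of $\hat f-f_0$ at frequency $s$ is bounded by $2\min(\mathcal H,e^{-s^2/2})$. So, for fixed $l$,

$$
\sup_y|(\hat f-f_0)^{(l)}(y)|\le L^C(\mathcal H+n^{-1}). \tag{6.4}
$$

In particular, $|S(\hat G)|\le L^C(\sqrt n\mathcal H+1)$. The left side of (6.3) is at least $-t\cdot S(\hat G)$, so $n\mathcal H^2\le L^C$.

Put $Y_i=f_0(X_i)/\hat f(X_i)$. The inequality $\int D\,dG_0\le0$ gives $\sum_i(Y_i-1)\le t\cdot S(\hat G)$. Together with (6.3), this yields $\sum_i(Y_i-1-\log Y_i)\le L^C$. Therefore $\max_iY_i\le L^C$ and

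$$
\sum_i(Y_i-1)^2\le L^C. \tag{6.5}
$$

Now $|\lambda-\sqrt n|\le CK^{-1/4}$ and $|\int\varphi g|\le\|g\|$. To prove (6.1), it remains to show that, for $|g|_*=1$,

$$
\frac1{\sqrt n}\sum_i\tilde g(X_i)(Y_i-1)+\sqrt n\int\tilde g(\hat f-f_0)=O(n^{-1/9}). \tag{6.6}
$$

We have $|\tilde g|+|\tilde g'|\le Ce^{(\Omega+B)|y|}$, which is $n^{o(1)}$ for $|y|\le12\sqrt L$. Outside this range the integral term is $O(n^{-1})$, by the Gaussian tails of both densities.

Let $I=\{|y|\le\sqrt{L/2}\}$. Then $\int_{I^c}f_0\le n^{-1/4+o(1)}$, and at most $n^{3/4+o(1)}$ observations lie outside $I$. Cauchy–Schwarz, applied with (6.5) to the sum and with the bound on $\mathcal H$ to the integral, shows that $I^c$ contributes at most $n^{-1/8+o(1)}$ to either term of (6.6).

On $I$ we have $f_0\ge n^{-1/4-o(1)}$. By (6.4), the function $\varrho=\hat f/f_0-1$ satisfies $|\varrho|+|\varrho'|\le n^{-1/4+o(1)}$ there. For $X_i\in I$ we thus have $Y_i-1=-\varrho(X_i)+O((Y_i-1)^2)$. So $I$ contributes

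$$
-\sqrt n\int_I\tilde g\varrho\,d(\mathbb F_n-F_0)+O(n^{-1/2+o(1)}),
$$

where $\mathbb F_n$ is the empirical distribution function and $F_0$ its expectation. Integration by parts, with $\mathbb E|\mathbb F_n(y)-F_0(y)|\le n^{-1/2}$, bounds this by $n^{-1/4+o(1)}$. This proves (6.6).

The first part of (6.2) follows from the same estimate on $I^c$ and from $\int_I\varrho^2f_0\le C\mathcal H^2$. ∎

*Proof of Lemma 2.2.* We work on the event of Lemma 6.1. Apply Lemma 5.3 to the restriction of $\hat G$ to $[-A,A]$, and keep its notation $g,u,\Gamma$. Then

$$
\hat g=g+v,\qquad v=\sqrt n\int_{|\theta|>A}E_\theta\,d\hat G\ge0.
$$

*Step 1: distant support points.* Let $\alpha$ be the smaller of $\Omega$ and the first support point of $\hat G$ in $[A,\infty)$, with $\alpha=\Omega$ if there is none. If $\alpha<\Omega$, then $\Lambda(\bar E_\alpha)=0$. Lemmas 6.1 and 5.2(i), with (5.5), then give $\langle\bar E_\alpha,\hat g\rangle\le\alpha^C$. If $\alpha=\Omega$, the same bound follows from (6.2), since $\Omega\ge L^{1/4}$. In both cases,

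$$
e^{-(\alpha-\sqrt K)^2/4}\langle\bar E_\alpha,v\rangle\le e^{-(\alpha-\sqrt K)^2/4}(\alpha^C+\Gamma)\le\varepsilon\Gamma.
$$

Argue in the same way on the negative half-line, and integrate Lemma 5.2(iii). This gives

$$
\|\Pi_Nv\|+|Tv|+\sup_{|s|\le\sqrt K}\langle\bar E_s,v\rangle\le\varepsilon\Gamma. \tag{6.7}
$$

Each of $g$ and $u$ is the sum of $g^\circ$, $c$ and a polynomial of degree less than $N$ and norm at most $3\Gamma$. By Lemma 5.2(ii), $\langle c,v\rangle\ge0$. The other two terms are controlled by (6.7), so

$$
\langle g,v\rangle\ge-\varepsilon\Gamma^2,\qquad\langle u,v\rangle\ge-\varepsilon\Gamma^2. \tag{6.8}
$$

Since $D$ vanishes on the support of $\hat G$, we have $\Lambda(g)=-\sqrt n\int D\,dG_0\ge0$. Lemma 5.3(ii) gives $\|g\|_+\le K^C\Gamma$. By Lemma 6.1 and (6.8),

$$
0\le\Lambda(g)\le K^C\Gamma-\|g\|^2+\varepsilon\Gamma^2.
$$

It follows that

$$
\Gamma\le K^C,\qquad 0\le-\int D\,dG_0\le K^Cn^{-1/2}. \tag{6.9}
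$$

From now on, factors $\Gamma$ can be absorbed into $\varepsilon$.

*Step 2: the score equations in low degrees.* We show that

$$
|\Lambda(P)|\le\varepsilon\|P\|\qquad\text{if }\deg P<K-M. \tag{6.10}
$$

As in [16], where the aim is to count support points, we study the gradient function in the complex plane. Lemmas 6.1 and 5.2(i), with (6.7) and (6.9), give $|D(z)|\le e^{K/2+C\sqrt K}$ on $|z|=\sqrt K$.

Let $Q$ be the polynomial of degree less than $K$ for which $(D+Q)/p^2$ is entire. Then

$$
D(z)+Q(z)=\frac{p(z)^2}{2\pi i}\oint_{|\zeta|=\sqrt K}\frac{D(\zeta)\,d\zeta}{p(\zeta)^2(\zeta-z)},\qquad |z|\le R.
$$

By (5.1) and Stirling's formula, $|D+Q|\le U|p|^2$ on $|z|\le R$, for a number $U=e^{C\sqrt K}/\sqrt{K!}$. Since $D\le0$, the polynomial $F=Q+Up^2$ is nonnegative on $[-2B,2B]$. The definition of $m$ and (6.9) give

$$
\int F\,dG_0\le K^Cn^{-1/2}+2Uh_m\le\frac{e^{C\sqrt K}}{\sqrt n}\le\frac{e^{C\sqrt K}h_{m-1}}{\sqrt{K!}}. \tag{6.11}
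$$

By the Markov–Lukács theorem (Theorem 1.21.1 of [17]),

$$
F=F_1^2+(4B^2-\theta^2)F_2^2
$$

for real polynomials with $\deg F_1\le m$ and $\deg F_2<m$. Both $\int F_i^2\,dG_0$ are bounded by (6.11). Write $F_i=\sum_k\gamma_{ik}p_k$. Since $h_{k+1}\le B^2h_k$, orthogonality gives

$$
\gamma_{ik}^2\le B^{2(m-k)}e^{C\sqrt K}/\sqrt{K!},\qquad k<m.
$$

The same bound holds for $k=m$, because comparison of leading coefficients gives $\gamma_{1m}^2=U+\gamma_{2,m-1}^2$.

By interlacing of zeros, $p_k(z)/p_{k+1}(z)$ is a convex combination of terms $1/(z-\theta)$ with $|\theta|\le B$. Thus $|p_k(z)|\le B^{k-m}|p(z)|$ for $|z|\ge2B$. With (5.1), we conclude that $F$, and hence $D$, is bounded by $e^{C\sqrt K}R^K/\sqrt{K!}$ on $|z|=R$.

As $\Lambda(H_k)=D^{(k)}(0)$, Cauchy's inequality gives

$$
\frac{|\Lambda(H_k)|}{\sqrt{k!}}\le e^{C\sqrt K}R^{K-k}\sqrt{\frac{k!}{K!}}\le e^{C\sqrt K}(2K^{-1/4})^{K-k},\qquad k\le K.
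$$

The coefficients of $P$ in the basis $H_k/\sqrt{k!}$ are at most $e^{C\sqrt K}\|P\|$. So (6.10) follows from (5.2).

*Step 3: the remaining degrees.* By (6.10), $\Lambda(u)=\Lambda(g)-\Lambda(\Pi_{K-M}g)\ge-\varepsilon$. Also $|u|_*\le e^{CK}$, by (5.6) and Lemma 5.3(ii). Insert $u$ in (6.1), and use (6.8) and Lemma 5.3(iv), to get

$$
\|u\|^2\le Z(u)+o(1)\|u\|+\varepsilon.
$$

Let $\zeta=\sum_{k<25K}Z(P_k)P_k$, so that $\|\zeta\|\le K^C$, and let $\zeta_W$ be its projection on $W$. Parts (ii) and (iii) of Lemma 5.3 give

$$
Z(u)\le\langle\zeta,u\rangle+\varepsilon\le\|\zeta_W\|\|u\|+\varepsilon.
$$

The space $W$ is nonrandom, so $\mathbb E\|\zeta_W\|^2\le5M$. Hence $\|u\|=O_p(\sqrt M)$, and Lemma 5.3(iv) yields

$$
|Tu|=O_p(M/\sqrt K)=O_p(1/\log K). \tag{6.12}
$$

*Step 4: the response to the multiplier.* Put $\kappa_j=\sum_{k<K-M}(T_jP_k)P_k$. Define $\kappa_j^0$ in the same way, with $q_j$ replaced by $\theta^{r_j}$. Parts (iii) and (iv) of Lemma 5.1 and the choice of $\sigma_j$ give

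$$
\|\kappa_j-\kappa_j^0\|\to0,\qquad T_i\kappa_j=\langle\kappa_i,\kappa_j\rangle\to1_{\{i=j\}}.
$$

By (6.7) and (6.12),

$$
T_j\hat g=\langle\kappa_j,g\rangle+T_ju+T_jv=\langle\kappa_j,\hat g\rangle+o_p(1).
$$

Apply (6.1) and (6.10) to $\kappa_j$, using (5.6). This gives $\langle\kappa_j,\hat g\rangle=Z(\kappa_j)+t_j+o(1)$. Therefore $S(\hat G)=\xi_n+t+o_p(1)$, with $\xi_{nj}=Z(\kappa_j^0)$.

It remains to find the limit law of $\xi_n$, or equivalently of $(Z(\kappa_j))_j$. By (5.5) and Lemma 5.2(i), uniformly in $i$,

$$
\mathbb E\tilde\kappa_j(X_i)=\int T_j\Pi_{K-M}E_\theta\,dG_i(\theta)=O(K^{-1/4}).
$$

So the covariance of $Z(\kappa_j)$ and $Z(\kappa_l)$ is $\langle\kappa_j,\kappa_l\rangle+o(1)$, whether or not the $G_i$ are equal. Finally, (5.6) gives

$$
\frac1{n^2}\sum_i\mathbb E\tilde\kappa_j(X_i)^4=\frac1n\int\tilde\kappa_j^4f_0\le\frac{e^{CK+C\Omega^2}}n\to0.
$$

Lyapunov's theorem now shows that $\xi_n\to_{\mathcal D}N(0,I_d)$. ∎
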